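\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}
\def\zz{\mathbb{Z}}
\def\qq{\mathbb{Q}}
\def\rr{\mathbb{R}}
\def\cc{\mathbb{C}}
\def\pp{\mathbb{P}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fm{\mathfrak{m}}
\DeclareMathOperator{\covgon}{cov.gon}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\End}{End}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{definition}[thm]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title{The covering gonality of the theta divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the covering gonality of the theta divisor of a very general
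principally polarised abelian variety of dimension $n$ grows at least
exponentially with $n$. In particular every dominant rational map from the
theta divisor to $\pp^{n-1}$ has exponentially large degree; the Gauss map has
degree $n!$. The same lower bound holds for a very general ample divisor of any
polarisation type. The proof uses tensor products of abelian varieties with
unimodular lattices. On the way we show that the theta functions of order four
on a very general principally polarised abelian variety separate exponentially
many points.
\end{abstract}

\maketitle

\thispagestyle{empty}

The gradient of the Riemann theta function presents a smooth theta divisor
$\Theta$ in dimension $n$ as a branched covering of $\pp^{n-1}$ of degree $n!$.
This covering is the Gauss map. Its ramification divisor was described by
de Jong \cite{dj} as the zero locus of an explicit theta function of order
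$n+1$ on $\Theta$. One may ask whether other theta functions on $\Theta$ could
give a covering of much smaller degree, or at least whether $\Theta$ is swept
out by curves that are coverings of $\pp^1$ of small degree. For a jacobian
there are such curves, with degree about $n/2$. In this paper we prove that on
a very general theta divisor both degrees are at least exponential in $n$.

The earlier lower bounds that we are aware of are linear in $n$. They come from
holomorphic forms and zero-cycles on the ambient abelian variety: see Pirola
\cite{pi}, Voisin \cite{vo} and Martin \cite{ma} for curves, \cite{ap}
\cite{cmnp} for maps to projective space, and the survey \cite{cm}. The general
method of \cite{bdelu} bounds the gonality by the number of points that the
canonical system separates. It gives nothing new here, because the canonical
map of $\Theta$ is the Gauss map, which identifies $z$ with $-z$.

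We bound instead the ramification of a pencil on a curve by the degree of the
curve in the abelian variety. Our starting point is the theorem of Engel and
Schreieder \cite{es}, which builds on \cite{egfs}, that the subvarieties of a
very general principally polarised abelian variety have large degree. (For
complete intersections, degrees of curves were used to bound gonalities in
\cite{ch} \cite{ccz}.) Together with a method of Helmke \cite{he} this gives an
inequality of the required shape, but with a constant that is eight times too
large. The main new observation is that the constant decreases when the abelian
variety is tensored with a lattice such as $E_8$.

\section{Definitions and main theorem} \label{mainthm}

We work over $\cc$. A property holds for a very general point of an irreducible
variety if it holds outside a countable union of proper closed subsets. The
gonality of an irreducible projective curve is the least degree of a
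non-constant map from its normalisation to $\pp^1$.

\begin{definition} (Cf. \cite{bdelu}) Let $X$ be an irreducible projective
variety of positive dimension. Its \emph{covering gonality} $\covgon X$ is the
least $d$ such that a very general point of $X$ lies on an irreducible curve of
gonality at most $d$. Its \emph{degree of irrationality} $\irr X$ is the least
degree of a dominant rational map from $X$ to $\pp^{\dim X}$.
\end{definition}

Both are birational invariants, and pulling back lines shows that
$\covgon X \leq \irr X$. An abelian variety contains no rational curves. So for
a smooth theta divisor in dimension $n \geq 2$ the Gauss map gives
\[ 2 \leq \covgon \Theta \leq \irr \Theta \leq n! \, . \]

\begin{example} \label{jacobian}
The theta divisor of the jacobian of a curve of genus $n \geq 2$ is a union of
translates of the curve. Hence $\covgon \Theta \leq (n+3)/2$ in this case.
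\end{example}

Our main result is the following.

\begin{thm} \label{main}
There is an absolute constant $c>0$ with the following property. If
$(A,\Theta)$ is a very general principally polarised abelian variety of
dimension $n \geq 2$, then
\[ \covgon \Theta \geq e^{cn} \, . \]
More generally, let $(A,L)$ be a very general polarised abelian variety of
dimension $n \geq 2$ and of any given type, and let $D$ be a very general
member of $|L|$. Then $\covgon D \geq e^{cn}$.
\end{thm}

The curves on $\Theta$ of gonality less than $e^{cn}$ are thus contained in a
countable union of proper closed subsets. A subvariety that is not contained in
this union is not covered by such curves, and we obtain:

\begin{cor} Every subvariety $Y$ of positive dimension through a very general
point of a very general theta divisor has $\irr Y \geq e^{cn}$. In particular,
if $f_1,\ldots,f_n$ are theta functions of any common order on $\Theta$ such
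that $(f_1:\ldots:f_n)$ is a dominant rational map to $\pp^{n-1}$, then this
map has degree at least $e^{cn}$.
\end{cor}

We say that a line bundle $L$ on $X$ \emph{separates $d$ points} if the
restriction map $H^0(X,L) \to H^0(F,L|_F)$ is surjective for every set $F$ of
at most $d$ distinct points of $X$. The first step of the proof is a result of
independent interest.

\begin{thm} \label{order4}
Let $(B,\Theta)$ be a very general principally polarised abelian variety of
sufficiently large dimension $k$. Then $O_B(4\Theta)$ separates $d$ points for
all $d \leq e^{k/12}$.
\end{thm}

\begin{example} On a jacobian of dimension $k$, the restriction of $4\Theta$ to
the curve has only $3k+1$ independent sections. So there $4\Theta$ does not
separate $3k+2$ points.
\end{example}

Theorem \ref{order4} is proved in Section \ref{separation}. In Section
\ref{ramification} we turn it into a bound for ramification, and in Section
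\ref{lattices} we improve this bound on special abelian varieties. The proof of
Theorem \ref{main} is completed in Section \ref{proof}.

\section{Separation of points} \label{separation}

The next proposition is a version for several points of Helmke's criterion for
freeness \cite{he}. We follow his method, and handle the different points in
the manner of Angehrn and Siu \cite{as}. We give the details, since it matters
that the number of points enters only as a linear factor.

\begin{prop} \label{helmke}
Let $X$ be a smooth projective variety of dimension $k$, let $L$ be an ample
line bundle on $X$, and let $d \geq 1$ and $\sigma > k$ be integers. Assume
that
\begin{equation} \label{degreecondition}
L^r \cdot Z > d \binom{k}{r} \sigma^r
\end{equation}
for all irreducible subvarieties $Z \subseteq X$ of dimension $r$, for
$1 \leq r \leq k$. Then $K_X \otimes L$ separates $d$ points.
\end{prop}

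We first fix some terminology (cf. \cite{km} \cite{la}). A \emph{$\qq$-ideal}
is a formal product $\fa = \prod \fa_i^{t_i}$ of non-zero ideal sheaves on $X$
with rational exponents $t_i \geq 0$. For a divisorial valuation $v$ we write
$a(v,\fa)$ for the log discrepancy of $v$ over $X$ minus $\sum t_i v(\fa_i)$.
We call $\fa$ log canonical, or lc, at a point $x$ if $a(v,\fa) \geq 0$ for all
$v$ whose centre contains $x$. In that case the centres of those among these
$v$ that have $a(v,\fa)=0$ are the lc centres through $x$, and we put
\[ \delta_x(\fa) = \max \{ t \, : \, \fa \cdot \fm_x^t \textrm{ is lc at } x \}
 = \min_v \frac{a(v,\fa)}{v(\fm_x)} \, . \]
The minimum is over the $v$ with centre $x$. It is attained by a divisor on any
log resolution of $\fa \cdot \fm_x$. Finally, we say that $\fa$ has
\emph{cost at most $b$} if there are positive integers $N_i$ such that each
$L^{\otimes N_i} \otimes \fa_i$ is globally generated and $\sum t_i N_i \leq b$.

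We use the following known facts. Their statements for $\qq$-ideals follow from
those for $\qq$-divisors by taking general members of the ideals.
\begin{enumerate}
\item[(A)] If $\fa$ is lc at $x$ and has an lc centre through $x$, then there
is a smallest such centre $Z_x$ (\cite{ka}, Section 1). If $r=\dim Z_x>0$, then
$\mult_x Z_x \leq \binom{k-1}{r-1} \leq \binom{k}{r}$ (\cite{he}, Theorem 4.3).
\item[(B)] On a log resolution of $\fa$, the union of the divisors with log
discrepancy $\leq 0$ meets every fibre in a connected set (\cite{km}, Theorem
5.48).
\item[(C)] If $\fa$ has cost at most $b<1$, then its multiplier ideal satisfies
$H^1(X,K_X \otimes L \otimes \mathcal{J}(\fa))=0$ (\cite{la}, Corollary
9.4.15).
\end{enumerate}

\begin{lem} \label{valuation}
Assume that $\fa$ is lc at $x$, that $Z$ is its only lc centre through $x$, and
that $\dim Z>0$. Then for every $M>0$ there is a divisorial valuation $v$ with
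centre $x$ such that
\[ a(v,\fa)=\delta_x(\fa) \, v(\fm_x) \quad , \quad v(I_Z) \geq M v(\fm_x) \, . \]
\end{lem}
\begin{proof} Put $\delta=\delta_x(\fa)$ and take a log resolution of
$\fa \cdot \fm_x \cdot I_Z$. Consider the divisors on it that meet the fibre
over $x$ and have log discrepancy zero for $\fa \cdot \fm_x^\delta$. Each of
them has centre $x$ or centre $Z$, and both kinds occur. By (B), some divisor
$E$ of the first kind meets some divisor $E'$ of the second kind. Let $v$ be
the monomial valuation with weights $1$ and $j$ along $E$ and $E'$ at the
generic point of a component of $E \cap E'$. Then
$a(v,\fa \cdot \fm_x^\delta)=0$, and we have $v(\fm_x)=\ord_E(\fm_x)$ and
$v(I_Z) \geq j$. It suffices to take the integer $j$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{helmke}]
Let $F$ be a non-empty set of at most $d$ points. By induction on the number of
points, it is enough to find a section of $K_X \otimes L$ that is non-zero at
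exactly one point of $F$.

We consider data $(\fa,b,Z,S)$ where $\fa$ is a $\qq$-ideal of cost at most
$b$, where $Z$ is an irreducible subvariety of $X$, and where $S$ is a
non-empty subset of $F \cap Z$. We call these data \emph{admissible} if
\begin{enumerate}
\item[(i)] $\fa$ is lc at the points of $S$, and at no other point of $F$;
\item[(ii)] either $Z=X$ and $\fa=O_X$, or $Z$ is the only lc centre through
$x$ for each $x$ in $S$;
\item[(iii)] $\delta_x(\fa) < \sigma(1-b)$ for each $x$ in $S$.
\end{enumerate}
Note that (iii) forces $b<1$. The data $(O_X,0,X,F)$ are admissible, as
$\delta_x(O_X)=k$.

Suppose that we have admissible data with $Z$ a point $x$. Then $S=\{x\}$. The
subscheme defined by $\mathcal{J}(\fa)$ contains $F$ and has $x$ as an isolated
point, so (C) gives a section that is non-zero at $x$ and vanishes on
$F \setminus \{x\}$. It remains to show that admissible data with
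$r=\dim Z>0$ can be replaced by admissible data with $Z$ of smaller dimension.

Take $N$ large. We have $h^0(Z,L^{\otimes N}) \sim (L^r \cdot Z) N^r/r!$, while
the length of $O_{Z,x}/\fm_{Z,x}^{\sigma N}$ is asymptotic to
$(\mult_x Z)(\sigma N)^r/r!$. By (A), (\ref{degreecondition}) and Serre
vanishing there is a section $s$ of $L^{\otimes N}$ on $X$ that is not
identically zero on $Z$ and lies in $I_Z+\fm_x^{\sigma N}$ for all $x$ in $S$.
Put $\fb=I_Z+(s)$. As $N$ is large, $L^{\otimes N} \otimes \fb$ is globally
generated. Let $t$ be the largest number such that
\[ \fa' = \fa \cdot \fb^{t/N} \]
is lc at some point of $S$, and let $S'$ be the set of points of $S$ where
$\fa'$ is lc. The number $t$ is rational, and $\fa'$ has cost at most $b+t$.

Let $x$ be in $S'$. Choose $v$ as in Lemma \ref{valuation} with $M=\sigma N$;
if $Z=X$, take for $v$ the order of vanishing at $x$. Then
$v(\fb) \geq \sigma N v(\fm_x)$, and therefore
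\[ \delta_x(\fa') \leq \frac{a(v,\fa')}{v(\fm_x)} \leq \delta_x(\fa) - t\sigma
< \sigma(1-b-t) \, . \]
So (i) and (iii) hold for $\fa'$, $b+t$ and $S'$. By the maximality of $t$,
some lc centre of $\fa'$ through $x$ lies in the zero locus of $\fb$. Hence the
smallest lc centre $Z_x$ of $\fa'$ through $x$ has dimension less than $r$.

We restore (ii) by two small perturbations. Let $Z'$ be maximal for inclusion
among the $Z_x$ with $x$ in $S'$, and put $S''=\{x \in S' : Z_x=Z'\}$. For $y$
in $S' \setminus S''$, the centre $Z_y$ contains no point $x$ of $S''$, since
otherwise it would properly contain $Z_x=Z'$. Multiply $\fa'$ by a small
positive power of the ideal of each of these $Z_y$. The result $\fa''$ agrees
with $\fa'$ near $S''$, and is not lc at any other point of $F$.

Next fix a log resolution of $\fa'' \cdot I_{Z'} \cdot \prod_{x \in F} \fm_x$
on which there is a divisor with centre $Z'$ and log discrepancy zero for
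$\fa''$. Let $\mu$ be the minimum of $\ord_E(\fa'')/\ord_E(I_{Z'})$ over all
such divisors $E$, and put
\[ \fa''' = (\fa'')^{1-\varepsilon} \cdot I_{Z'}^{\mu \varepsilon} \]
with $\varepsilon>0$ small and rational. Consider the divisors on the
resolution whose centre contains a given point $x$ of $S''$. Those with
positive log discrepancy for $\fa''$ still have positive log discrepancy for
$\fa'''$. Those with log discrepancy zero have a centre containing $Z'$. If the
centre is larger than $Z'$, the log discrepancy becomes positive. If it is
$Z'$, the log discrepancy stays non-negative, and it stays zero for at least
one divisor. Thus $\fa'''$ is lc at $x$ and has $Z'$ as an lc centre. Any lc
centre of $\fa'''$ through $x$ is the image of a component of an intersection
of divisors of the last kind. It is therefore contained in $Z'$ and is also an
lc centre of $\fa''$, so it equals $Z'$. This is (ii).

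The two perturbations change the cost, and the numbers $\delta_x$ for $x$ in
$S''$, by arbitrarily small amounts. Moreover, failing to be lc at a point is
an open condition on the exponents. So $\fa'''$, $Z'$ and $S''$ give admissible
data, as required.
\end{proof}

The degrees that we need are supplied by the following result.

\begin{thm} \label{engelschreieder}
\emph{(Engel and Schreieder, \cite{es}, Theorem 1.1)} Let $(B,\Theta)$ be a
very general principally polarised abelian variety of dimension $k$, and let
$Z \subset B$ be a subvariety of codimension $j$ with $1 \leq j<k$. Then the
cohomology class of $Z$ is $m \, \Theta^j/j!$, where the positive integer $m$
is divisible by all primes $p \leq (j+1)/2$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{order4}]
We apply Proposition \ref{helmke} with $L=O_B(4\Theta)$ and $\sigma=k+1$. Let
$Z$ have dimension $r \geq 1$ and class $m \, \Theta^{k-r}/(k-r)!$. Fix a small
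$\varepsilon>0$. By Theorem \ref{engelschreieder} and the prime number theorem
there is a $\gamma>0$, depending only on $\varepsilon$, such that
$m \geq \gamma \, e^{(1/2-\varepsilon)(k-r)}$. As $\Theta^k=k!$ we have
$L^r \cdot Z = 4^r m \, r! \binom{k}{r}$. Using $x^r/r! \leq e^x$ we find
\begin{eqnarray*}
\frac{L^r \cdot Z}{\binom{k}{r} \sigma^r}
& \geq & \gamma \, e^{(1/2-\varepsilon)k} \,
\frac{r!}{(\sqrt{e} \, \sigma/4)^r} \\
& \geq & \gamma \exp \left( \Big( \frac{1}{2}-\varepsilon \Big) k -
\frac{\sqrt{e}}{4} (k+1) \right) \, .
\end{eqnarray*}
Now $1/2-\sqrt{e}/4 = 0.0878\ldots > 1/12$. So for $\varepsilon=1/1000$ and $k$
large, the right hand side exceeds $e^{k/12}$. Since $K_B$ is trivial, the
theorem follows.
\end{proof}

\section{Ramification} \label{ramification}

In this section and the next, curves are smooth, connected and projective. Let
$\pi : C \to C'$ be a finite morphism of curves. The fibre product
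$C \times_{C'} C$ is a reduced divisor on $C \times C$. We write it as
$\Delta + \sum Y_i$, with $\Delta$ the diagonal and the $Y_i$ irreducible. The
degree of the ramification divisor of $\pi$ is then
\begin{equation} \label{ramsum}
\deg \Ram(\pi) = \sum_i Y_i \cdot \Delta \, .
\end{equation}
Indeed, where $\pi$ is given by $t \mapsto t^e$, the divisor $\sum Y_i$ has
local equation $(s^e-t^e)/(s-t)$, and this restricts to $et^{e-1}$ on $\Delta$.

We single out the part of the ramification that is seen by a map to an abelian
variety.

\begin{definition} Let $\pi : C \to \pp^1$ be finite, and let $u : C \to A$ be
a morphism to an abelian variety. We put
\[ r(\pi,u) = \sum Y_i \cdot \Delta \, , \]
where the sum is over those components $Y_i$ of $C \times_{\pp^1} C$ on which
$(x,y) \mapsto u(x)-u(y)$ is non-constant. We say that a principally polarised
abelian variety $(A,\Theta)$ has \emph{property $R(d,\rho)$} if
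\[ r(\pi,u) \leq \rho \cdot \deg u^* \Theta \]
for all such $C$, $\pi$ and $u$ with $\deg \pi \leq d$.
\end{definition}

All terms $Y_i \cdot \Delta$ are non-negative. If $Y_i$ meets $\Delta$, then
$u(x)-u(y)$ vanishes somewhere on $Y_i$. So in the definition we may replace
``non-constant'' by ``not identically zero''.

\begin{lem} \label{formal}
\emph{(i)} If $u$ is birational onto its image and $C$ has genus $h$, then
$r(\pi,u)=2h-2+2\deg \pi$.

\emph{(ii)} If $\varphi : A \to A'$ is an isogeny, then
$r(\pi,\varphi u)=r(\pi,u)$.

\emph{(iii)} If $u=(u_1,u_2)$ is a map to a product, then
$r(\pi,u) \leq r(\pi,u_1)+r(\pi,u_2)$.
\end{lem}
\begin{proof} In case (i) the difference $u(x)-u(y)$ vanishes identically on no
$Y_i$, and we apply (\ref{ramsum}) and the Hurwitz formula. Statements (ii) and
(iii) are immediate from the definition.
\end{proof}

The next argument is the usual determinant argument for the positivity of
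tautological bundles on Hilbert schemes of points (cf. \cite{cg}).

\begin{prop} \label{determinant}
Let $L$ be a line bundle on an abelian variety $A$ that separates $d$ points.
Then $r(\pi,u) \leq 2 \deg u^*L$ whenever $\deg \pi \leq d$.
\end{prop}
\begin{proof} Let $C'$ be the normalisation of the image of $(\pi,u)$ in
$\pp^1 \times A$. We have factorisations $\pi=\pi'q$ and $u=u'q$ with
$q : C \to C'$ finite. The $Y_i$ on which $u(x)-u(y)$ vanishes identically are
precisely the components of $C \times_{C'} C$ other than $\Delta$. Applying
(\ref{ramsum}) to both $\pi$ and $q$ we get
\[ r(\pi,u) = \deg \Ram(\pi) - \deg \Ram(q) = \deg q \cdot \deg \Ram(\pi') \, . \]
A general fibre of $\pi'$ is reduced, has at most $d$ points, and is mapped
injectively by $u'$. Hence the evaluation map
\[ H^0(A,L) \otimes O_{\pp^1} \longrightarrow \pi'_* u'^* L \]
is generically surjective, and its target has non-negative degree. By
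Riemann-Roch and the Hurwitz formula this degree equals
$\deg u'^*L - \frac{1}{2} \deg \Ram(\pi')$. Multiplying by $2\deg q$ gives the
result.
\end{proof}

Combining this with Theorem \ref{order4} we obtain:

\begin{cor} \label{eight}
A very general principally polarised abelian variety of sufficiently large
dimension $k$ has property $R(d,8)$ for all $d \leq e^{k/12}$.
\end{cor}

For the main theorem we will need an indecomposable principally polarised
abelian variety with property $R(d,1)$.

\section{Lattices} \label{lattices}

Let $(B,\Theta_B)$ be a principally polarised abelian variety with Riemann form
$E_B$, and let $\Lambda$ be a positive definite unimodular lattice of rank $l$.
The abelian variety $B \otimes \Lambda$, which is isomorphic to $B^l$, has
first homology group $H_1(B,\zz) \otimes \Lambda$. The form
$E_B \otimes \langle \cdot,\cdot \rangle$ defines a principal polarisation
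$\Theta_{B \otimes \Lambda}$ on it. Each $\lambda$ in $\Lambda$ gives a
homomorphism
\[ p_\lambda = \mathrm{id} \otimes \langle \lambda,\cdot \rangle :
B \otimes \Lambda \longrightarrow B \, . \]

Let $\Sigma$ be the set of shortest non-zero vectors of $\Lambda$. Let $N$ be
their number and $m=\langle \lambda,\lambda \rangle$ their common norm.
Following Venkov \cite{ve}, one calls $\Lambda$ \emph{strongly perfect} if
$\Sigma$ is a spherical $4$-design. This means that
\begin{equation} \label{design}
\sum_{\lambda \in \Sigma} \langle \lambda,x \rangle^2 =
\frac{Nm}{l} \langle x,x \rangle \quad , \quad
\sum_{\lambda \in \Sigma} \langle \lambda,x \rangle^4 =
\frac{3Nm^2}{l(l+2)} \langle x,x \rangle^2
\end{equation}
for all $x$ in $\Lambda \otimes \rr$.

\begin{example} \label{twolattices}
The root lattice $E_8$, with $l=8$ and $m=2$, and the shorter Leech lattice
$O_{23}$, with $l=23$ and $m=3$, are unimodular and strongly perfect \cite{ve}.
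The ratio $3m/(l+2)$ equals $3/5$ for the first and $9/25$ for the second.
\end{example}

\begin{prop} \label{tensor}
Assume that $B$ has property $R(d,\rho)$ and that $\Lambda$ is unimodular and
strongly perfect. Then $B \otimes \Lambda$ has property $R(d,\rho')$ with
\[ \rho' = \frac{3m}{l+2} \, \rho \, . \]
\end{prop}
\begin{proof} The Riemann form of $p_\lambda^* \Theta_B$ is
$E_B \otimes \langle \lambda,\cdot \rangle \langle \lambda,\cdot \rangle$. So
the first identity in (\ref{design}) gives a numerical equivalence
\begin{equation} \label{frame}
\sum_{\lambda \in \Sigma} p_\lambda^* \Theta_B \equiv
\frac{Nm}{l} \, \Theta_{B \otimes \Lambda} \, .
\end{equation}
For non-zero $x$ in $\Lambda \otimes \rr$, the Cauchy-Schwarz inequality and
(\ref{design}) give
\[ \# \{ \lambda \in \Sigma \, : \, \langle \lambda,x \rangle \neq 0 \} \geq
\frac{ \left( \sum \langle \lambda,x \rangle^2 \right)^2 }
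{ \sum \langle \lambda,x \rangle^4 } = \frac{N(l+2)}{3l} \, . \]
Let $f : Y \to B \otimes \Lambda$ be a non-constant map from an irreducible
curve. Its derivative at a general point gives a non-zero vector $\xi$ in
$T_0B \otimes \Lambda$. Contracting $\xi$ with a suitable real linear form on
$T_0B$ gives a non-zero $x$ in $\Lambda \otimes \rr$, and
$\langle \lambda,x \rangle \neq 0$ implies $dp_\lambda(\xi) \neq 0$. Hence
$p_\lambda f$ is non-constant for at least $N(l+2)/3l$ of the vectors $\lambda$
in $\Sigma$.

Now let $\pi : C \to \pp^1$ have degree at most $d$, and let
$u : C \to B \otimes \Lambda$ be a morphism. By what we have just seen, each
$Y_i$ that occurs in $r(\pi,u)$ occurs in $r(\pi,p_\lambda u)$ for at least
$N(l+2)/3l$ values of $\lambda$. Using (\ref{frame}) we find
\begin{eqnarray*}
\frac{N(l+2)}{3l} \, r(\pi,u) & \leq &
\sum_{\lambda \in \Sigma} r(\pi,p_\lambda u) \\
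& \leq & \rho \sum_{\lambda \in \Sigma} \deg u^* p_\lambda^* \Theta_B
\; = \; \rho \, \frac{Nm}{l} \deg u^* \Theta_{B \otimes \Lambda} \, ,
\end{eqnarray*}
which is the required inequality.
\end{proof}

The proposition can be applied repeatedly, and $d$ does not change in the
process. To reach all large dimensions we will use both lattices of Example
\ref{twolattices} and take a product. The next lemma makes this product
indecomposable, at the cost of a factor $4$.

\begin{lem} \label{glue}
Let $B_1,B_2$ be non-isogenous principally polarised abelian varieties of
dimension at least $2$ with endomorphism ring $\zz$. Let $\Lambda_1,\Lambda_2$
be positive definite unimodular lattices, and let $(A_0,\Theta_0)$ be the
product of $B_1 \otimes \Lambda_1$ and $B_2 \otimes \Lambda_2$. Then there are
an indecomposable principally polarised abelian variety $(A,\Theta)$ and an
isogeny $\varphi : A \to A_0$ with $\varphi^* \Theta_0 \equiv 4\Theta$.
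\end{lem}
\begin{proof} Write $H_i=H_1(B_i,\zz)$ as an orthogonal sum of a hyperbolic
plane $\zz a_i \oplus \zz b_i$ and a non-zero lattice $H_i'$. By a theorem of
Eichler (\cite{mh}, II.6.4), $\Lambda_i$ is in a unique way an orthogonal sum
of indecomposable sublattices $\Lambda_{ij}$, so that every orthogonal summand
of $\Lambda_i$ is a sum of some of these. The lattice $\Gamma_0=H_1(A_0,\zz)$,
with its Riemann form $E$, is the orthogonal sum of the unimodular lattices
$\Gamma_{ij}=H_i \otimes \Lambda_{ij}$. Choose a primitive vector $w_{ij}$ in
each $\Lambda_{ij}$, and put
\[ w = \sum_{i,j} a_i \otimes w_{ij} \quad , \quad
T(x) = x + \frac{1}{2} E(x,w) \, w \quad , \quad \Gamma = T(\Gamma_0) \, . \]
The transvection $T$ preserves $E$, so $E$ is integral and unimodular on
$\Gamma$. Thus $A=(\Gamma_0 \otimes \rr)/\Gamma$, with the complex structure
and the form $E$ of $A_0$, is principally polarised. As
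$2\Gamma \subset \Gamma_0$, multiplication by $2$ induces an isogeny
$\varphi : A \to A_0$ with $\varphi^* \Theta_0 \equiv 4\Theta$.

Suppose that $A$ is decomposable. Then there is an idempotent $P \neq 0,1$ in
\[ \End(A) \otimes \qq = \End(\Lambda_1 \otimes \qq) \times
\End(\Lambda_2 \otimes \qq) \]
that is self-adjoint for $E$ and preserves $\Gamma$. Its two components
$P_1,P_2$ are orthogonal projections. The map $T$ is the identity on
$H_i' \otimes \Lambda_i \otimes \qq$, so this subspace meets $\Gamma$ in
$H_i' \otimes \Lambda_i$. It follows that $P_i$ preserves $\Lambda_i$. Hence
$P$ is the projection onto a sum of some, but not all, of the
$\Gamma_{ij} \otimes \qq$.

Choose a $\Gamma_{ij}$ in the image of $P$. Since $a_i \otimes w_{ij}$ is
primitive, there is an $x$ in $\Gamma_{ij}$ with $E(x,w)=1$. The vector
\[ y = (1-P)T(x) = \frac{1}{2} (1-P) w \]
lies in $\Gamma$. We have $E(y,w)=0$, so $y=T^{-1}(y)$ lies in $\Gamma_0$. This
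is impossible, because $(1-P)w$ is a primitive vector of $\Gamma_0$.
\end{proof}

\begin{prop} \label{special}
Put $c_0=3 \cdot 10^{-8}$. For every sufficiently large $n$ there is an
indecomposable principally polarised abelian variety of dimension $n$ that has
property $R(d,1)$ for all $d \leq e^{c_0 n}$.
\end{prop}
\begin{proof} Let $\Lambda_1=E_8^{\otimes 7}$ and
$\Lambda_2=O_{23}^{\otimes 4}$. Their ranks $l_1=8^7$ and $l_2=23^4$ are
coprime. So we can write $n=l_1k_1+l_2k_2$ with integers satisfying
$|k_1-k_2| \leq l_1+l_2$, and then $k_i = n/(l_1+l_2)+O(1)$. As
$12(l_1+l_2) = 28523916 < 1/c_0$, we have $e^{c_0n} \leq e^{k_i/12}$ for large
$n$.

Let $B_1,B_2$ be very general and non-isogenous, of dimensions $k_1,k_2$, and
let $d \leq e^{c_0n}$. By Corollary \ref{eight} both have property $R(d,8)$. We
have
\[ 8 \, (3/5)^7 < 1/4 \quad , \quad 8 \, (9/25)^4 < 1/4 \, , \]
so by Proposition \ref{tensor} both $B_i \otimes \Lambda_i$ have property
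$R(d,1/4)$. By Lemma \ref{formal}(iii) so does their product $A_0$. Take
$\varphi : A \to A_0$ as in Lemma \ref{glue}. For $u : C \to A$ and
$\deg \pi \leq d$, Lemma \ref{formal}(ii) gives
\[ r(\pi,u) = r(\pi,\varphi u) \leq \frac{1}{4} \deg u^* \varphi^* \Theta_0
= \deg u^* \Theta \, . \qedhere \]
\end{proof}

\section{Proof of the main theorem} \label{proof}

We need two more lemmas. The first rests on the adjunction inequality for
covering families, as used in \cite{bdelu}.

\begin{lem} \label{covering}
Let $(A,\Theta)$ be an indecomposable principally polarised abelian variety of
dimension at least $2$ with property $R(d,1)$. Then $\covgon \Theta > d$.
\end{lem}
\begin{proof} The divisor $\Theta$ is irreducible. By a theorem of Ein and
Lazarsfeld (\cite{el}, Theorem 1) it is normal and has rational singularities.
Being Gorenstein, it has canonical singularities. So on a resolution
$\nu : X \to \Theta$ we have $K_X = \nu^*(\Theta|_\Theta)+G$ with $G$ effective.

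Suppose that $\covgon \Theta \leq d$. Then there are a smooth family
$\mathcal{C} \to S$ of curves of gonality at most $d$ over a smooth base, and a
dominant morphism $f : \mathcal{C} \to X$ that maps a general fibre
birationally onto its image. After cutting down $S$ we may assume that $f$ is
generically finite, so that $K_{\mathcal{C}}-f^*K_X$ is effective. Let $C$ be a
general fibre, let $h$ be its genus, and put $u=\nu f|_C$. Then $u$ is
birational onto its image, and
\[ 2h-2 = K_{\mathcal{C}} \cdot C \geq f^*K_X \cdot C \geq \deg u^* \Theta \, . \]
Choose $\pi : C \to \pp^1$ of degree at most $d$. Lemma \ref{formal}(i) gives
$r(\pi,u) > 2h-2 \geq \deg u^* \Theta$. This contradicts property $R(d,1)$.
\end{proof}

The second lemma is known (cf. \cite{gk}, Proposition 2.2 and \cite{ch},
Proposition 1.7). We recall the argument.

\begin{lem} \label{specialisation}
Let $\mathcal{D} \to T$ be a flat projective family of integral varieties of
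positive dimension over an irreducible variety. If one fibre has covering
gonality greater than $d$, then so does a very general fibre.
\end{lem}
\begin{proof} The smooth curves of gonality at most $d$ with a non-constant map
to a fibre form countably many irreducible families. If none of these families
dominates the irreducible variety $\mathcal{D}$, then a very general fibre has
covering gonality greater than $d$. Suppose that one of them dominates
$\mathcal{D}$. By properness of the space of stable maps, every point of every
fibre then lies on the image of a non-contracted component of a limit of these
curves. By the theory of admissible covers, each component of such a limit has
gonality at most $d$. So every fibre has covering gonality at most $d$,
contrary to the assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a polarisation type $(d_1,\ldots,d_n)$. Up to translation, the pairs
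$(A,D)$ with $D$ an integral divisor defining a polarisation of this type are
the fibres of a flat family over an irreducible variety. One can take an open
subset of a projective bundle over a moduli space of polarised abelian
varieties with level structure.

Let $n$ be large, and let $(A,\Theta)$ be as in Proposition \ref{special}. By
Lemma \ref{covering} we have $\covgon \Theta > e^{c_0n}$. Take a symplectic
basis $a_1,\ldots,a_n,b_1,\ldots,b_n$ of $H_1(A,\zz)$. The sublattice spanned
by the $a_i$ and the $d_ib_i$ defines an isogeny $\psi : A' \to A$ such that
$D'=\psi^{-1}(\Theta)$ has type $(d_1,\ldots,d_n)$. The divisor $D'$ is normal,
being \'etale over $\Theta$, and connected, being ample. So it is integral.
Gonality does not increase on passing to the image of a curve, and therefore
$\covgon D' \geq \covgon \Theta$. Lemma \ref{specialisation} now gives
$\covgon D > e^{c_0n}$ for a very general pair of the given type.

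This leaves finitely many values of $n \geq 2$, independent of the type. For
these we use that $\covgon D \geq 2$, and replace $c_0$ by a smaller positive
constant $c$.
\end{proof}

\begin{rem} We have not tried to optimise the constant. We do not know whether
the covering gonality of a very general theta divisor grows exponentially or,
like the degree of the Gauss map, factorially. Our argument also gives no bound
for the gonality of arbitrary curves on the abelian variety itself. It depends
on the inequality $2h-2 \geq \deg u^*\Theta$, and this fails once $u$ is
composed with multiplication by a large integer.
\end{rem}

\end{document}
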